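\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bbox}{\ \hfill\rule[-1mm]{2mm}{3.2mm}}

\title{{\sc The inverse integrating factor \\ and the completeness of \\
compact Lorentzian manifolds.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle \vspace{-1.5cm}

\begin{abstract}
We study timelike, lightlike and spacelike geodesic completeness on
compact Lorentzian manifolds. These three properties are independent
for non--compact manifolds, and it is a long--standing question whether
compactness links them, in particular whether an incomplete compact
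manifold must contain an incomplete lightlike geodesic. We answer this
question in every dimension. On compact surfaces the three properties
are equivalent. On the torus of any dimension $n\geq 3$, each of their
eight combinations is realized by a smooth metric. It follows that the
completeness of a compact Lorentzian manifold is a conformal invariant
in dimension two and in no higher dimension. On surfaces, the proofs read the
reciprocal of the momentum of a geodesic as an inverse integrating
factor, so that its affine length is governed by the derivatives of a
Poincar\'e map.
\end{abstract}
{\small{\noindent 2020 {\it AMS Subject Classification:} 53C50, 53C22,
34C05, 37E35}}

\section{Introduction and statement of the main results \label{sect1}}

Let $(M,g)$ be a Lorentzian manifold without boundary, of signature
$(-,+,\dots,+)$. All the objects in this work are of class
$\mathcal{C}^\infty$. The geodesics of $g$ are the non--constant
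solutions of
\begin{equation}\label{geod}
\nabla_{\dot\gamma}\dot\gamma=0,
\end{equation}
where $\nabla$ is the Levi--Civita connection. The number
$g(\dot\gamma,\dot\gamma)$ is constant along each of them. The geodesic
is timelike, lightlike or spacelike according to whether this number is
negative, zero or positive, and we call this its {\em causal character}.

\begin{definition}
A maximal solution of {\rm (\ref{geod})} is {\em incomplete} if it is
not defined on the whole of $\R$. The metric $g$ is {\em timelike},
{\em lightlike} or {\em spacelike complete} if it has no incomplete
geodesic of that causal character. It is {\em complete} if it has the
three properties.
\end{definition}

The examples of Kundt \cite{Kundt}, Geroch \cite{Geroch} and Beem
\cite{Beem} show that none of the three properties implies another one.
These examples are not compact. A compact Lorentzian manifold can also
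be incomplete, but the classical example, the Clifton--Pohl torus
\cite{ONeill}, is incomplete in the three senses at once.

There is a reason to expect that compactness links the three
properties. On a compact manifold the velocity of an incomplete
geodesic is unbounded, so its direction approaches the light cone and
accumulates on lightlike geodesics. However, Romero and S\'anchez
\cite{RS93} showed that incompleteness need not pass to a limit of
geodesics, even on a torus. This leads to the following questions,
which are discussed in the survey \cite{CS}.
\begin{itemize}
\item[(Q1)] Are the three kinds of completeness independent for compact
manifolds? In particular, does every incomplete compact Lorentzian
manifold have an incomplete lightlike geodesic?
\item[(Q2)] Is completeness a conformal invariant of compact Lorentzian
manifolds?
\end{itemize}
The two questions are related. On a compact manifold a conformal change
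multiplies the affine speed of lightlike geodesics by a factor bounded
above and below, so it preserves lightlike completeness.

To our knowledge, only special classes of metrics have been treated.
The three properties are equivalent for locally symmetric metrics
(Lafuente \cite{Lafuente}) and for tori with a non--trivial Killing
field (S\'anchez \cite{Sanchez}). All three hold for a compact manifold
which is homogeneous \cite{Marsden}, has constant curvature
\cite{Carriere,Klingler}, has a timelike conformal Killing field
\cite{RS95}, or has a parallel lightlike vector field \cite{LS,MZ}. The
closest work to the present one is that of Carri\`ere and Rozoy
\cite{CR} on the two--dimensional torus. They proved that lightlike
completeness forces the two lightlike foliations to be topologically
linearizable, and they obtained a converse in generic situations.
\newline

On surfaces we use a notion from the qualitative theory of planar differential
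systems. Let $X$ be a vector field on a surface with an area form
${\rm vol}$. An {\em inverse integrating factor} of $X$ is a solution
$V$ of
\begin{equation}\label{iif}
XV=V\dv X .
\end{equation}
Let $\Pi$ be the Poincar\'e map along a regular orbit between two
transversal sections, with parameters denoted by $\xi$, and put
$\tilde V=V/{\rm vol}(X,\partial_\xi)$ on them. Garc\'{\i}a, Giacomini
and Grau \cite[Theorem 2]{GGG} showed that
\begin{equation}\label{ggg}
\tilde V(\Pi(\xi))=\tilde V(\xi)\,\Pi'(\xi),
\end{equation}
and they used this identity to compute the multiplicity of limit cycles
and the cyclicity of homoclinic loops. The identity only involves the
values of $V$ on one orbit, so it holds for any solution of (\ref{iif})
along that orbit.

On a Lorentzian surface the velocity of a lightlike geodesic is $X/V$,
where $X$ is a lightlike vector field and $V$ solves (\ref{iif}) along
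the orbit. Its affine length is therefore $\int V\,dt$. By (\ref{ggg}),
$V$ also measures the distance to the neighboring orbits. The other
geodesics obey the same equations up to a perturbation of order $V^2$.
When $\int V\,dt$ is finite, this perturbation is too small to be seen
at the scale $V$, and we get our first result.

\begin{theorem}\label{th-surf}
On a compact Lorentzian surface, timelike, lightlike and spacelike
completeness are equivalent.
\end{theorem}

This removes the restrictions from the converse in \cite{CR}.

\begin{corollary}\label{cor-surf}
Let $g$ be a Lorentzian metric on $\T^2$ whose lightlike directions are
spanned by two global vector fields. Then $g$ is complete if, and only
if, both lightlike foliations are topologically conjugate to linear
foliations. On every compact surface, completeness depends only on the
conformal class of the metric.
\end{corollary}

Our main result says that no relation at all survives in higher
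dimension.

\begin{theorem}\label{th-main}
Let $n\geq3$ and let $\mathcal S$ be any subset of
$\{\mbox{timelike},\mbox{lightlike},\mbox{spacelike}\}$. There is a
Lorentzian metric on $\T^n$ for which $\mathcal S$ is exactly the set
of causal characters of the incomplete geodesics. The same holds on
$\T^3\times N$ for every compact manifold $N$.
\end{theorem}

\begin{corollary}\label{cor-conf}
For every $n\geq 3$ there are a complete Lorentzian metric $g$ on
$\T^n$ and positive functions $\Omega$, arbitrarily close to $1$ in the
$\mathcal C^\infty$ topology, such that $\Omega g$ is timelike and
spacelike incomplete.
\end{corollary}

These four statements answer (Q1) and (Q2) in all dimensions, and they
are proved in Section \ref{sect2}. The metrics of Theorem \ref{th-main}
contain a surface on which the lightlike orbits spiral towards closed
ones. On a surface, the quotient of two inverse integrating factors is
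a first integral. We show that, after a correction, the corresponding
quotient in $M$ is essentially monotone. This forces every incomplete
geodesic to approach the surface extremely fast. A bounded transversal
force, which depends on the causal character, then decides which
geodesics are able to do so. Our metrics are not analytic, and we do
not know the answer for analytic metrics in dimension $n\geq 3$.
\newline

Section \ref{sect2} deals first with surfaces and then with the
construction in higher dimension. Apart from (\ref{ggg}), the only
results quoted in the proofs are the classical ones on flows on the
torus, which are needed for Corollary \ref{cor-surf}. Section
\ref{sect3} presents three examples.

\section{Additional results and proofs \label{sect2}}

We shall use repeatedly that a maximal solution of a differential
equation with a finite forward time of existence leaves every compact
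set for good.

Let $(M,g)$ be a compact Lorentzian surface. Passing to a finite
covering does not affect any kind of completeness, so we may assume
that there are lightlike vector fields $X,Y$ with $g(X,Y)=1$. Then
there is a $1$--form $\omega$ such that $\nabla_ZX=\omega(Z)X$ and
$\nabla_ZY=-\omega(Z)Y$ for all $Z$. Taking divergences with respect to
the area of $g$, we have
\begin{equation}\label{bracket}
\dv X=\omega(X),\qquad [X,Y]=-\omega(Y)\,X-(\dv X)\,Y .
\end{equation}
For $E\in\R$ we consider the system
\begin{equation}\label{sysE}
\gamma'=X+EV^2\,Y,\qquad V'=V\left(\dv X+EV^2\,\omega(Y)\right),
\end{equation}
where the prime is the derivative with respect to $t$. For $E=0$ the
second equation is (\ref{iif}). We call a solution on a half--line
$[t_0,\infty)$ {\em short} if $V>0$, $V\to0$ and
$\int_{t_0}^\infty V\,dt<\infty$.

\begin{lemma}\label{lem-short}
There is an incomplete geodesic with $g(\dot\gamma,\dot\gamma)=2E$ if,
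and only if, system {\rm (\ref{sysE})} has a short solution for one of
the frames $\pm(X,Y)$, $\pm(Y,X)$.
\end{lemma}
{\em Proof.} Let $s$ be the affine parameter and write
$\dot\gamma=uX+vY$. Equation (\ref{geod}) reads
$\dot u=-u\,\omega(\dot\gamma)$, $\dot v=v\,\omega(\dot\gamma)$, and
$uv=E$. Where $u>0$, the substitution $V=1/u$, $ds=V\,dt$ turns these
equations into (\ref{sysE}). Thus a short solution gives a geodesic
whose velocity blows up in finite affine time.

Conversely, suppose that $\gamma$ is incomplete, say in the forward
direction. Then $|u|+|v|\to\infty$. Since $uv$ is constant, one of the
two components tends to infinity, and after changing the frame we have
$u\to+\infty$. So $V\to0$ and $\int V\,dt=\int ds$ is finite. Finally
$t\to\infty$, because $(\log V)'$ is bounded. \bbox
\newline

The next lemma is a bounded distortion argument in the spirit of
Schwartz \cite{Schwartz}. As in \cite{GGG}, we use curvilinear
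coordinates $(t,n)$ along an orbit, and, in agreement with (\ref{ggg}), we measure
$n$ in units of $V$. We denote the flow of $Y$ by $\varphi^n$.

\begin{lemma}\label{lem-shadow}
Let $(\gamma,V)$ be a short solution of {\rm (\ref{sysE})}, let
$\hat E\in\R$ and let $|\nu_0|\leq 1/2$. If $t_0$ is large enough,
there are functions $n$ and $\hat V$ on $[t_0,\infty)$ with
\[
n(t_0)=\nu_0V(t_0),\qquad |n|\leq V,\qquad V/3\leq\hat V\leq3V,
\]
such that $\hat\gamma(t)=\varphi^{n(t)}(\gamma(t))$ and $\hat V$ form,
after a change of time, a short solution of {\rm (\ref{sysE})} with $E$
replaced by $\hat E$.
\end{lemma}
{\em Proof.} For $m\in M$ we write
$D\varphi^n(X(m))=A(m,n)X+B(m,n)Y$. Since
$(\varphi^n)_*X=X+n[X,Y]+O(n^2)$, formula (\ref{bracket}) gives
\[
A=1+O(n),\qquad B=-n\dv X(m)+O(n^2),
\]
uniformly in $m$. With $A$ and $B$ evaluated at $(\gamma(t),n(t))$, we
have $\hat\gamma'=AX+(B+EV^2+n')Y$. Hence $(\hat\gamma,\hat V)$ solves
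the required system in the time $\hat t=\int A\,dt$, provided that
\begin{equation}\label{sysn}
n'=-B-EV^2+\hat EA\hat V^2,\qquad
\hat V'=A\hat V\left(\dv X+\hat E\hat V^2\omega(Y)\right)(\hat\gamma).
\end{equation}
We put $n=\nu V$ and $\hat V={\rm e}^\mu V$. As long as
$|\nu|,|\mu|\leq1$,
\begin{gather*}
n'=n\dv X(\gamma)+O(V^2),\qquad (\log V)'=\dv X(\gamma)+O(V^2),\\
(\log\hat V)'=\dv X(\gamma)+O(V).
\end{gather*}
The divergence cancels in the equations for $\nu$ and $\mu$. We get
$|\nu'|+|\mu'|\leq CV$, where $C$ does not depend on $t_0$. Choose
$t_0$ with $C\int_{t_0}^\infty V\,dt<1/2$, and take $\nu(t_0)=\nu_0$,
$\mu(t_0)=0$. The solution never leaves the square $|\nu|,|\mu|<1$, so
it exists for all $t\geq t_0$. Since $A\to1$ and $\hat V\leq 3V$, it is
short. \bbox
\newline

{\em Proof of Theorem} \ref{th-surf}. By Lemmas \ref{lem-short} and
\ref{lem-shadow}, an incomplete geodesic for one value of $E$ gives an
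incomplete geodesic for every value of $E$. \bbox
\newline

{\em Proof of Corollary} \ref{cor-surf}. The last assertion follows
from Theorem \ref{th-surf} and the conformal invariance of lightlike
completeness.

Suppose that $g$ is incomplete. Then (\ref{sysE}) has a short solution
with $E=0$, for a suitable frame. We apply Lemma \ref{lem-shadow} with
$\hat E=0$ and $\nu_0=1/2$. In the universal covering we get two orbits
of $X$ whose distance tends to zero. They are different, because an
orbit of a non--singular planar vector field meets a transversal arc at
most once. Different leaves of a linear foliation are at positive
distance, and the lift of a homeomorphism of $\T^2$ is uniformly
continuous. So the foliation of $X$ is not conjugate to a linear one.

Conversely, suppose that the foliation of $X$ is not conjugate to a
linear one. A smooth oriented foliation of $\T^2$ is conjugate to a
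linear one if all its leaves are closed, and also if none of them is
closed (Kneser \cite{Kneser} and Denjoy \cite{Denjoy}). Hence $X$ has
both closed and non--closed orbits. By the Poincar\'e--Bendixson
theorem in the complement of a closed orbit, some orbit spirals towards
a closed orbit as $t\to\infty$. On a short section through the latter,
the return map $\Pi$ has an interval $J$ whose forward iterates are
pairwise disjoint. Then $\int_J\sum_j(\Pi^j)'\,d\xi<\infty$, so
$\sum_j(\Pi^j)'(\xi)<\infty$ for some $\xi\in J$.

Let $V$ be a positive solution of (\ref{iif}) along the orbit of $\xi$.
By (\ref{ggg}), its value at the $j$th return is comparable to
$(\Pi^j)'(\xi)$. The return times and $(\log V)'$ are bounded, so this
solution is short. Thus $g$ is incomplete. \bbox
\newline

We now construct the metrics of Theorem \ref{th-main}. We first choose
two auxiliary functions on $(-\infty,2]$. Let $\sigma$ be a smooth
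function such that
\begin{itemize}
\item $\sigma=0$ for $y\leq-1$, and $\sigma={\rm e}^{-1/(y+1)}$ for $y$
slightly larger than $-1$;
\item $\sigma'>0$ on $(-1,-1/2]$, and $\sigma=1+y^3$ on $[-1/2,2]$.
\end{itemize}
Then $0\leq\sigma\leq9$. By inspection near $y=-1$ and $y=0$, and by
compactness elsewhere, there is $C_0>0$ with
\begin{equation}\label{C0}
\sigma\left(|1-\sigma|+y^2\right)\leq C_0\,\sigma'
\qquad\mbox{on }(-\infty,2].
\end{equation}
Let $\psi$ be a smooth function with $\psi'\leq1/4$ everywhere,
$\psi'=1/4$ for $y\leq-2$, and $\psi=2C_0+10(2-y)$ on $[-1,2]$. We fix
$\ell>2$ such that $\psi(-\ell)<0$.

We use coordinates $\theta\in\R/\Z$, $x\in\R/12\Z$ and
$y\in\R/(\ell+6)\Z$ on $\T^3$. The restriction of $\sigma$ to
$[-\ell-1,2]$ is extended to a smooth non--negative function on the
$y$--circle. We also choose the following smooth periodic functions.
\begin{itemize}
\item $W_0(y)\geq0$ vanishes exactly on $[-\ell,1]$, and it equals
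${\rm e}^{-1/d}$ at distance $d\in(0,1]$ from this interval.
\item $\rho(x)\geq0$ vanishes exactly on $[0,1]\cup[4,5]\cup[8,9]$, and
it equals ${\rm e}^{-1/d^2}$ at distance $d\in(0,1]$ from this set. We
call $0,4,8$ the {\em left ends} and $1,5,9$ the {\em right ends}.
\item $\chi(y)$ equals $y$ in a neighborhood of $y=0$.
\item $a(x)$ and $b(x)$ are arbitrary for the moment.
\end{itemize}
We put
\[
W=W_0(y)+\rho(x)\sigma(y),\qquad G=\delta\,a(x)\chi(y),\qquad
\Omega=1+\delta\,b(x)\chi(y),
\]
where $\delta>0$ is so small that $GW<1$ and $\Omega>0$.

Let $(N,h)$ be a compact Riemannian manifold, possibly a point. We
denote by $k,P,p$ the momenta conjugate to $\theta,x,y$, and by $q$ a
covector of $N$. The metric $g$ on $\T^3\times N$ is defined by its
dual quadratic form
\begin{equation}\label{metric}
g^*=\frac1\Omega\left(WP^2-2kP+Gk^2+p^2+h^*(q,q)\right).
\end{equation}
It is Lorentzian because $GW<1$.

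Consider the geodesics with $g(\dot\gamma,\dot\gamma)=-\varepsilon$, so
that $\varepsilon>0$ is the timelike case. They are the orbits of the
Hamiltonian $\frac12\Omega\,(g^*+\varepsilon)$ on its zero level. The
time $\tau$ of this Hamiltonian is related to the affine parameter by
$ds=\Omega\,d\tau$, so it can be used to test completeness. From now on
a dot denotes $d/d\tau$. The quantities $k$ and $h^*(q,q)$ are
conserved. With $U(x,y)=k^2G+\varepsilon\Omega+h^*(q,q)$, the remaining
equations are
\begin{equation}\label{sys}
\begin{array}{ll}
\dot x=WP-k,\qquad & \dot P=-\frac12\left(W_xP^2+U_x\right),
\vspace{0.2cm}\\
\dot y=p, & \dot p=-\frac12\left(W_yP^2+U_y\right),
\end{array}
\end{equation}
on the level
\begin{equation}\label{level}
WP^2+p^2+U=2kP .
\end{equation}
A geodesic is incomplete exactly when $|P|+|p|$ blows up in finite
time. Multiplying the affine parameter by a non--zero constant, we may
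assume that $k=0$ or $k=1$. This does not change the sign of
$\varepsilon$. Below, $C$ and the constants in $O(\cdot)$ may depend on
the solution, but not on $\tau$.

\begin{lemma}\label{lem-end}
The solutions with $k=0$ are complete. If a solution with $k=1$ blows
up as $\tau\to T^-$, with $T<\infty$, then $P\to+\infty$, the function
$\dot x$ is bounded near $T$, and $x$ tends to a left end.
\end{lemma}
{\em Proof.} If $k=0$, then $p$ and $WP^2$ are bounded by
(\ref{level}). Since $W$ is non--negative and has bounded second
derivatives, it satisfies the well--known inequality
$|W_x|\leq C\sqrt W$. Hence $|\dot P|\leq C(1+|P|)$ and there is no
blow--up.

If $k=1$, then $p^2\leq2P+C$, so $P\to+\infty$. Near $T$, equation
(\ref{level}) gives $0\leq WP\leq3$. Thus $|\dot x|\leq2$ and $x$ has a
limit $x_*$. If $x_*$ is not an end, then $|\rho'|\leq C\rho$ near
$x_*$, so $|W_x|\leq CW$ and $|\dot P|\leq CP$. If $x_*$ is a right
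end, then $W_x\geq0$ near $x_*$ and $\dot P\leq C$. Both cases
contradict $P\to+\infty$. \bbox
\newline

In the next two results we fix a solution with $k=1$ which blows up as
$\tau\to T^-$. We translate $x$ so that $x\to0$. All the estimates are
meant for $\tau$ close to $T$. Since $W_0\leq3/P$, the distance from
$y$ to $[-\ell,1]$ tends to zero, and we regard $y$ as a number in
$[-\ell-1,2]$. We define
\[
z=\frac{\rho P}{2},\qquad \kappa=\frac{p^2}{2P},\qquad
w=\frac{W_0P}{2},\qquad \Lambda=-\frac{\rho'P}{2}.
\]
These four functions are non--negative, and (\ref{level}) becomes
\begin{equation}\label{level2}
\kappa+w+\sigma z=1+O(1/P).
\end{equation}
In particular $\kappa$, $w$ and $\sigma z$ are at most $2$.

The function $z$ has the following meaning. On the surface $y=0$ the
metric is the one in Example 1 below. Along its spiraling lightlike
geodesics, both $\rho/2$ and $1/P$ are inverse integrating factors, and
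$z$ is their quotient. Away from this surface $z$ is no longer
constant. We correct it with a term of virial type, and we put
\[
\zeta=z+\frac12\,\rho'(x)\,\psi(y)\,p,\qquad
\mathcal D=\kappa+w+z\sigma y^2 .
\]

\begin{lemma}\label{lem-mono}
We have $|\zeta-z|\leq o(1)\sqrt z$ as $\tau\to T^-$, and
\begin{equation}\label{mono}
\dot\zeta\ \geq\
\Lambda\left(2\sigma\,|\zeta-1|+\frac18\,\mathcal D\right)-CP^{-3/4}.
\end{equation}
\end{lemma}
{\em Proof.} When $x\geq0$, the quantities $z$, $\zeta$, $\dot\zeta$
and $\Lambda$ vanish and there is nothing to prove. Let $x<0$ and put
$\lambda=-\rho'/\rho=2|x|^{-3}$. Then $\Lambda=\lambda z$ and, near
$x=0$,
\begin{equation}\label{flat}
\lambda\geq1,\qquad |\rho''|\leq C\rho\lambda^2,\qquad
\rho\lambda^3\leq C\rho^{3/4}.
\end{equation}
From (\ref{sys}) we get
\begin{equation}\label{xP}
\dot x=2w+2\sigma z-1,\qquad \dot P=\Lambda\sigma P+O(1).
\end{equation}
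Using (\ref{level2}) and $\Lambda/P=\rho\lambda/2$, we obtain
\[
\dot z=-\Lambda\dot x+\Lambda\sigma z+O(\rho)
=\Lambda(\kappa-w)+O(\rho\lambda).
\]
System (\ref{sys}) also gives
\[
\frac{d}{d\tau}(\psi p)
=P\left(2\psi'\kappa-\psi\sigma'z-\tfrac12\psi W_0'P\right)+O(1).
\]
Since $\dot x$ is bounded, we deduce that
\begin{equation}\label{dzeta}
\begin{aligned}
\dot\zeta&=\Lambda\,\mathcal Q
+O\left(\rho\lambda+\rho\lambda^2|p|\right),\\
\mathcal Q&=(1-2\psi')\kappa+\psi\sigma'z
+\left(\tfrac12\psi W_0'P-w\right).
\end{aligned}
\end{equation}

We bound the three terms of $\mathcal Q$ from below.
\begin{itemize}
\item We have $1-2\psi'\geq1/2$ everywhere, and $1-2\psi'=21$ where
$\sigma\neq0$. Hence $1-2\psi'\geq\frac12+2\sigma$.
\item On $[-1,2]$ we have $\psi\geq2C_0$, and $\sigma'=0$ for
$y\leq-1$. By (\ref{C0}),
$\psi\sigma'\geq2\sigma|1-\sigma|+\sigma y^2$.
\item The third term vanishes on $[-\ell,1]$. At distance $d>0$ from
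this interval, $\psi$ has the sign of $W_0'$ and is bounded away from
zero. There the third term equals $(|\psi|/d^2-1)w$. Since $d\to0$, it
is at least $19w\geq(\frac12+2\sigma)w$.
\end{itemize}
On the other hand, by (\ref{level2}),
\[
|z-1|\leq z|1-\sigma|+|\sigma z-1|\leq z|1-\sigma|+\kappa+w+C/P .
\]
Altogether,
\begin{equation}\label{Q}
\mathcal Q\geq2\sigma|z-1|+\tfrac12\mathcal D-C/P .
\end{equation}

It remains to absorb the errors. From $|p|=\sqrt{2P\kappa}$ we get
\[
\rho\lambda^2|p|=2\sqrt{\rho\lambda^3}\,\sqrt{\Lambda\kappa},\qquad
|\zeta-z|\leq C\sqrt{\rho\lambda^2}\,\sqrt{z\kappa}.
\]
The second estimate and (\ref{flat}) prove the first assertion of the
lemma. By the inequality between the arithmetic and geometric means,
the error term in (\ref{dzeta}) is at most
$\frac18\Lambda\kappa+C\rho\lambda^3$. Likewise, since
$\sigma^2z\leq18$, we have
$2\sigma|\zeta-z|\leq\frac18\kappa+C\rho\lambda^2$. Thus
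(\ref{dzeta}) and (\ref{Q}) give
\[
\dot\zeta\geq\Lambda\left(2\sigma|\zeta-1|+\tfrac14\mathcal D\right)
-C(1+z)\rho\lambda^3 .
\]
If $z\leq2$, then $\rho\leq4/P$, and (\ref{mono}) follows from
(\ref{flat}).

If $z>2$, we claim that $\mathcal D\geq1/8$. This is clear if
$\kappa+w\geq1/4$. Otherwise (\ref{level2}) gives
$1/2\leq\sigma z\leq3/2$. Then $\sigma\leq3/4$, which implies
$y<-1/2$, and so $z\sigma y^2\geq1/8$. This proves the claim. Now
$(1+z)\rho\lambda^3\leq2\rho\lambda^2\Lambda$ and
$\rho\lambda^2\to0$. So the error is smaller than
$\frac18\Lambda\mathcal D$, and (\ref{mono}) holds again. \bbox

\begin{proposition}\label{prop-conf}
As $\tau\to T^-$ we have $x<0$, $\dot x\to1$,
\begin{equation}\label{conf}
|y|\leq C\rho(x)^{1/8}\qquad\mbox{and}\qquad
\ddot y\leq-\frac\delta2\left(a(x)+\varepsilon\,b(x)\right).
\end{equation}
\end{proposition}
{\em Proof.} Fix $\tau_0$ close to $T$ and let
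$R(\tau)=\exp\int_{\tau_0}^\tau\Lambda\sigma$. This function is
non--decreasing. By (\ref{xP}), $R/P$ lies between two positive
constants, so $R\to\infty$. For $|m|\leq2$, inequality (\ref{mono})
gives
\begin{equation}\label{weight}
\frac{d}{d\tau}\Big(R^m(\zeta-1)\Big)\geq
\frac18R^m\Lambda\mathcal D-CR^{m-3/4}.
\end{equation}
We first take $m=-2$. Since $|\zeta|\leq CP$, we have
$R^{-2}(\zeta-1)\to0$. Integrating (\ref{weight}) from $\tau$ to $T$,
and using that $R$ is monotone and $T$ is finite, we get
$\zeta-1\leq CR^{-3/4}$. Next we take $m=3/4$ and integrate from
$\tau_0$ to $\tau$. Together with the upper bound just obtained, this
yields
\begin{equation}\label{int}
|\zeta-1|\leq CR^{-3/4},\qquad
\int_{\tau_0}^TR^{3/4}\Lambda\mathcal D\,d\tau<\infty .
\end{equation}
By the first assertion of Lemma \ref{lem-mono}, $z\to1$. Hence,
eventually, $x<0$, $\Lambda=\lambda z\geq1$, and $\rho$ is comparable
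to $1/R$.

Since $R\to\infty$ and $\sigma\leq9$, the integral of $\Lambda$
diverges. By (\ref{int}), $\mathcal D\to0$ along some sequence
$\tau_j\to T$. Then (\ref{level2}) gives $\sigma(y(\tau_j))\to1$, that
is, $y(\tau_j)\to0$.

Let $S(y)=\int_0^y\sqrt{\sigma(\eta)}\,|\eta|\,d\eta$. On
$[-\ell-1,2]$ we have $y^2\leq C|S(y)|$. Along the solution,
\[
\left|\frac{d}{d\tau}S(y)\right|=\sqrt{2P\,\kappa\,\sigma y^2}
\leq CR^{1/2}\,\mathcal D
\leq CR^{-1/4}\cdot R^{3/4}\Lambda\mathcal D .
\]
We integrate from $\tau$ to $\tau_j$ and let $j\to\infty$. By
(\ref{int}) we get $y^2\leq CR^{-1/4}\leq C\rho^{1/4}$, which is the
first inequality in (\ref{conf}).

In particular $y\to0$. So eventually $w=0$, and $\dot x\to1$ by
(\ref{xP}). Finally, near $y=0$ we have $W_y=3\rho y^2\geq0$ and
$U_y=\delta(a+\varepsilon b)$. The second inequality in (\ref{conf})
now follows from (\ref{sys}). \bbox
\newline

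We can now decide, for each end, which geodesics blow up at it. In the
following statement the end is translated to $x=0$, and we put
\[
\beta(x)={\rm e}^{-1/|x|}\sin(1/|x|),\qquad \beta(0)=0 .
\]
This is a smooth function.

\begin{proposition}\label{prop-end}
Let $k=1$ and $\varepsilon\in\R$, and let $x=0$ be a left end.
\begin{itemize}
\item[{\rm (a)}] If $a+\varepsilon b$ vanishes identically near $x=0$,
there is an incomplete geodesic with
$g(\dot\gamma,\dot\gamma)=-\varepsilon$.
\item[{\rm (b)}] If, near $x=0$, the function $a+\varepsilon b$ is a
positive constant or a non--zero multiple of $\beta$, then no solution
with this value of $\varepsilon$ blows up forward in time with
$x\to0$.
\end{itemize}
\end{proposition}
{\em Proof.} (a) We take $q=0$. Near $x=0$ both $W_y$ and $U_y$ vanish
on $y=0$, so the set $y=p=0$ is invariant by (\ref{sys}). On it we have
$W=\rho$ and $U=\varepsilon$. For small $x<0$, one branch of
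(\ref{level}) is
\[
P=\frac{1+\sqrt{1-\varepsilon\rho(x)}}{\rho(x)},\qquad\mbox{on which}
\qquad\dot x=\sqrt{1-\varepsilon\rho(x)}.
\]
The corresponding solution reaches $x=0$ in finite time, and
$P\to\infty$.

(b) In both cases there are $c>0$ and $r_j\to\infty$ such that
$a+\varepsilon b\geq c\,{\rm e}^{-r_j}$ on the intervals
$J_j=[-1/r_j,\,-1/(r_j+1)]$. Suppose that a solution blows up with
$x\to0$. By Proposition \ref{prop-conf}, for large $j$ it crosses $J_j$
during a time interval $[\tau_j-h_j,\tau_j+h_j]$ with
$h_j\geq1/(4r_j^2)$. On this interval
\[
|y|\leq C{\rm e}^{-r_j^2/8},\qquad
\ddot y\leq-\tfrac12\,\delta c\,{\rm e}^{-r_j}.
\]
Therefore
\[
\tfrac12\,\delta c\,{\rm e}^{-r_j}h_j^2\leq
2y(\tau_j)-y(\tau_j-h_j)-y(\tau_j+h_j)\leq4C{\rm e}^{-r_j^2/8}.
\]
This is false for large $j$. \bbox
\newline

{\em Proof of Theorem} \ref{th-main}. We assign one left end to each
causal character. If that character belongs to $\mathcal S$, we
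prescribe $a$ and $b$ near its end, translated to $x=0$, as follows:
\[
\begin{array}{lcc}
 & (a,b) & a+\varepsilon b \vspace{0.1cm}\\
\mbox{timelike} & (1,-1) & 1-\varepsilon\\
\mbox{lightlike} & (0,\beta) & \varepsilon\beta\\
\mbox{spacelike} & (1,1) & 1+\varepsilon
\end{array}
\]
Near the remaining left ends, and near all the right ends, we take
$(a,b)=(1,0)$. We extend $a$ and $b$ smoothly to the circle, and we
consider the metric (\ref{metric}).

Proposition \ref{prop-end}(a), with $\varepsilon=1$, $0$ and $-1$
respectively, gives an incomplete geodesic of each character in
$\mathcal S$.

Consider now a geodesic whose character is not in $\mathcal S$. By
Lemma \ref{lem-end} we may assume that $k=1$. At every left end,
$a+\varepsilon b$ satisfies the hypothesis of Proposition
\ref{prop-end}(b). Indeed, the first row can only be present if
$\varepsilon\leq0$, the second one if $\varepsilon\neq0$, and the third
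one if $\varepsilon\geq0$. By Lemma \ref{lem-end}, the geodesic does
not blow up forward in time.

For the backward direction we make the change
$(\tau,x,p)\mapsto(-\tau,9-x,-p)$. It transforms (\ref{sys}) and
(\ref{level}) into equations of the same form, with $\rho$, $a$ and $b$
replaced by their reflections. It also interchanges the left and the
right ends. All the new left ends have $a+\varepsilon b=1$, so there is
no backward blow--up either. Hence the geodesic is complete.

The case of $\T^n$ corresponds to $N=\T^{n-3}$. \bbox
\newline

{\em Proof of Corollary} \ref{cor-conf}. Let $g$ be the metric
(\ref{metric}) with $a\equiv1$ and $b\equiv0$. It is complete by the
previous proof. Let $b_0$ be a smooth function equal to $-1$ near one
left end and to $1$ near another one. For small $\eta>0$, the metric
with $a\equiv 1$ and $b=\eta b_0$ is $\Omega g$, where
$\Omega=1+\eta\delta b_0\chi$. Proposition \ref{prop-end}(a) applies to
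it with $\varepsilon=1/\eta$ at the first end and with
$\varepsilon=-1/\eta$ at the second one. Finally, $\Omega\to1$ in the
$\mathcal C^\infty$ topology as $\eta\to0$. \bbox

\section{Examples \label{sect3}}

The first example is the two--dimensional model behind our
construction. The second one gives complete tori which are not covered
by the criterion of the timelike conformal Killing field. The third one
extends Theorem \ref{th-main} to other signatures.
\newline

{\bf Example 1.} Let $\rho(x)$ be any smooth periodic function. On
$\T^2$ we consider
\[
g=-\rho(x)\,d\theta^2-2\,d\theta\,dx,\qquad g^*=\rho P^2-2kP .
\]
The vector fields $X=-\partial_\theta+\frac12\rho\,\partial_x$ and
$Y=\partial_x$ are lightlike, and $g(X,Y)=1$. The function $\rho$ is an
inverse integrating factor of $X$. By (\ref{ggg}), the return map to
$\theta=0$ satisfies $\rho(\Pi(x))=\rho(x)\Pi'(x)$.

Suppose that $\rho>0$ on an interval $(x_0,x_1)$ and $\rho(x_1)=0$. The
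orbits in this band spiral towards the closed orbit $x=x_1$. They carry
lightlike geodesics with $V=1/P=\rho/2$, whose affine length is
$\int V\,dt=\int dx<\infty$. By Theorem \ref{th-surf}, $g$ is then
incomplete in the three senses, in agreement with \cite{Sanchez}.

With $\rho$ as in Section \ref{sect2}, this is the metric induced by
(\ref{metric}) on the surface $y=0$, for a fixed point of $N$. That
surface has incomplete geodesics of all three characters. Such a curve,
normalized with $k=1$, is a geodesic of the ambient metric only where
$a+\varepsilon b=0$. This is how the third dimension separates the
causal characters.
\newline

{\bf Example 2.} Arnold \cite{Arnold} constructed analytic
diffeomorphisms $\Pi$ of the circle with irrational rotation number
which are not $\mathcal C^1$ conjugate to a rotation. Let
$X=\partial_\theta+f(\theta,x)\partial_x$ be a smooth vector field on
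$\T^2$ with such a return map. Let $g$ be any Lorentzian metric for
which $X$ and $\partial_x$ are lightlike. By Denjoy's theorem and
Corollary \ref{cor-surf}, $g$ is complete.

This does not follow from \cite{RS95}. A timelike conformal Killing
field $K$ would be transversal to $X$ and would preserve its foliation.
Then $V={\rm vol}(X,K)$ would be an inverse integrating factor of $X$
without zeros. By (\ref{ggg}), $\Pi$ would preserve the smooth density
$d\xi/|\tilde V|$, and so it would be smoothly conjugate to a rotation.
\newline

{\bf Example 3.} The proof of Theorem \ref{th-main} uses only two facts
about $(N,h)$: the quantity $h^*(q,q)$ is conserved, and $q$ stays
bounded. Both hold when $N$ is a torus with a constant metric of any
signature. In this way (\ref{metric}) gives metrics of every signature
with at least one negative and two positive directions. Changing $g$
into $-g$ covers the remaining indefinite signatures in dimension
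$n\geq3$. Thus, for every indefinite signature in dimension $n\geq3$,
the three kinds of completeness are independent on $\T^n$.

\end{document}
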